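\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{note}[thm]{Note}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Om}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\numberwithin{equation}{section}

\title[Symplectic Fano manifolds with arbitrary fundamental group]{Constructing symplectic Fano manifolds with arbitrary fundamental group via open mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

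\begin{document}
\begin{abstract}
A closed symplectic manifold is called Fano if its symplectic form represents its first Chern class. We prove that, in one fixed dimension and in all higher ones, every finitely presented group is the fundamental group of a symplectic Fano manifold (Theorem \ref{main}). As an application, we find infinitely many homotopy types of simply connected symplectic Fano manifolds of the same dimension. We know of no earlier simply connected example that is not diffeomorphic to a Fano variety.

The proof turns Kartal's open symplectic mapping tori, whose boundary does not depend on the monodromy, into a surgery that preserves the Fano condition (Theorem \ref{surgery}). We apply this surgery to products of flat Hamiltonian fibrations over surfaces.
\end{abstract}
\maketitle
\tableofcontents
\parskip0.6em
\parindent0em

\section{Introduction}
\subsection{Statement of results}
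The topology of a smooth complex Fano variety is very restricted. It is simply connected and has Todd genus $1$. By Koll\'ar, Miyaoka and Mori \cite{KMM}, there are only finitely many deformation types in each dimension. One would like to know how much of this is symplectic. Following Fine and Panov \cite{FP10}, call a closed connected symplectic manifold $(X,\omega)$ a \textbf{symplectic Fano manifold} if
\begin{equation}
c_1(X)=[\omega]\in H^2(X;\R).
\end{equation}

In dimension $4$, such a manifold is diffeomorphic to a del Pezzo surface; see Ohta and Ono \cite{OO}, who build on work of Gromov, McDuff and Taubes. In dimension $6$, Lindsay and Panov \cite{LP} proved simple connectivity and Todd genus $1$ in the presence of a Hamiltonian circle action. Starting in dimension $12$, there are non-algebraic examples. These are the twistor spaces of hyperbolic manifolds, which are symplectic by Reznikov \cite{Rez} and Fano by Fine and Panov \cite{FP10}. Related locally homogeneous examples appear in Della Vedova and Gatti \cite{DVG}.

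These examples are recognized by their fundamental groups, which are lattices in non-compact semisimple Lie groups. This leaves two questions which, as far as we know, have remained open.
\begin{enumerate}
\item Which groups are fundamental groups of symplectic Fano manifolds?
\item Is a simply connected symplectic Fano manifold diffeomorphic to a Fano variety? Are there at least only finitely many in each dimension?
\end{enumerate}
With no condition on $c_1$, every finitely presented group occurs by Gompf \cite{Gom}. With the condition $c_1=0$, the same holds by Fine and Panov \cite{FP13}. We answer both questions in high dimensions:

\begin{thm}\label{main}
There is an integer $n_0$ with the following property. For every $n\geq n_0$ and every finitely presented group $G$, there is a sequence of symplectic Fano manifolds of dimension $2n$ with fundamental group $G$, whose Euler characteristics and Todd genera tend to infinity.
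\end{thm}

Taking $G$ to be trivial gives:
\begin{cor}\label{cor:sc}
For every $n\geq n_0$, there are infinitely many homotopy types of simply connected symplectic Fano $2n$-manifolds that are not homotopy equivalent to any smooth Fano variety. Their symplectic forms admit no compatible complex structure.
\end{cor}

If one allows the fundamental group to vary, finiteness fails even after fixing the volume and all other Chern numbers:
\begin{cor}\label{cor:chern}
For every $n\geq n_0$, there are symplectic Fano $2n$-manifolds $X_d$, $d\geq 1$, with the same Chern numbers and with $\pi_1(X_d)\cong\Z/d$.
\end{cor}

\begin{rk}
The proof gives $n_0=48h+6$. Here $h\geq 3$ is any integer such that a certain Hamiltonian circle action on the one-point blow-up of $\CP^2$ is a product of $h$ commutators in the universal cover of the Hamiltonian group. Such an $h$ exists by a theorem of Banyaga, but we have no estimate for it. We do not address the existence of non-algebraic examples in dimensions $6$, $8$ and $10$.
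\end{rk}

Gompf imposes relations in the fundamental group by summing along symplectic tori with trivial normal bundle. A symplectic Fano manifold contains no such torus, since its area would be zero. Our substitute comes from Kartal \cite{Kar}. Given a compactly supported exact symplectomorphism $\phi$ of a Weinstein domain $M$, he forms the flat $M$-fibration $T_\phi$ over the one-holed torus $T_0$ with monodromies $\phi$ and $1_M$. The monodromy around $\partial T_0$ is trivial, so $T_\phi$ is an exact symplectic manifold with the same boundary as $T_0\times M$. Kartal distinguishes these fillings by their wrapped Fukaya categories.

We use the geometric half of this idea: wherever the product is embedded in a closed symplectic manifold, it can be exchanged for the twisted filling. In our version, the fiber is a surface, the base has higher genus, and the fibration has Lefschetz singularities. The monodromies along the handles of the base cancel the Dehn twists, so the boundary is still that of the product. This leads to:

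\begin{thm}\label{surgery}
Let $S$ be a compact surface of genus $h\geq3$ with one boundary component. There are a compact surface $B$ with one boundary component and genus a positive multiple of $h$, and area forms $\sigma_B$ and $\sigma_S$, with the following property.

Let $X$ and $Y$ be symplectic Fano manifolds, where $Y$ is simply connected and $\dim X=\dim Y+4$. Let
\begin{equation}
j_1,\dots,j_r:(B\times S\times Y,\ \sigma_B+\sigma_S+\omega_Y)\longrightarrow X
\end{equation}
be symplectic embeddings with disjoint images. Then there is a symplectic Fano manifold $X'$ of the same dimension as $X$ with
\begin{equation}\label{eq:pi1}
\pi_1(X')\cong\pi_1(X)/\nc{j_{1*}\pi_1(S),\dots,j_{r*}\pi_1(S)}.
\end{equation}
Each Chern number of $X'$ differs from that of $X$ by $r$ times a constant that is independent of $X$ and of the embeddings.
\end{thm}
Here and below, $\nc{\cdot}$ denotes the normal closure.

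\begin{rk}
Several ingredients have close precedents. Changing the fundamental group by regluing along a coisotropic submanifold is the idea of Luttinger surgery; see Auroux, Donaldson and Katzarkov \cite{ADK}, and Baldridge and Kirk \cite{BK}. Lefschetz fibrations are used to realize arbitrary groups by Amor\'os, Bogomolov, Katzarkov and Pantev \cite{ABKP}, and commutators are used to prescribe singular fibers by Korkmaz and Ozbagci \cite{KO}. Kotschick and Morita \cite{KM} use Banyaga's theorem to make a bundle flat after adding handles to its base. The number $1/6$ in Lemma \ref{lem:flat} is, up to normalization, the mixed action--Maslov invariant of Polterovich \cite{Pol}.
\end{rk}

\subsection{Summary of the proof of Theorem \ref*{main}}
To apply Theorem \ref{surgery}, we need a symplectic Fano manifold containing many copies of $B\times S\times Y$. We build one in three steps.

First, we find a flat Hamiltonian fibration over a closed surface whose vertical Chern class exceeds the class of the fiberwise symplectic form by a positive multiple of the base class. Taking a fiber power multiplies this excess and leaves the genus of the base unchanged. For a large enough power, the excess outweighs the negative Euler characteristic of the base, and the total space becomes Fano. We fix such a power once and for all, and call its fiber $F$. Pulling back by a pinch map of degree $m$ gives symplectic Fano manifolds fibered over surfaces $\Sigma$ whose area grows linearly in $m$.

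Second, we show that the preimage of a subsurface $U\cong S$ of $\Sigma$ contains a symplectic product $S\times F$ as soon as $U$ has large area, even if the monodromy over $U$ is non-trivial. This is where it matters that the monodromy is Hamiltonian.

Third, we choose subsurfaces $U\subset\Sigma$ such that killing their fundamental groups turns $\pi_1(\Sigma)$ into $G$. These subsurfaces overlap, because they have to share the available area. We therefore take the product of two such fibrations. The second factor supplies the copies of $B\times F$ needed for surgery on the first, and separates the overlapping regions. The first factor does the same for the second.

\subsection{Outline}
Section \ref{sec:flat} contains the first two steps. In Section \ref{sec:surgery}, we construct the open mapping tori with singular fibers and prove Theorem \ref{surgery}. In Section \ref{sec:examples}, we carry out the third step and deduce Theorem \ref{main} and its corollaries.

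Throughout, surfaces are connected and oriented, area forms are positive, and cohomology has real coefficients.

\section{Structures on flat fibrations}\label{sec:flat}
\subsection{Fano structures}
Let $(F,\omega_F)$ be a closed symplectic manifold, let $\Sigma$ be a compact surface with universal cover $\tilde\Sigma$, and let $\rho:\pi_1(\Sigma)\to\Ham(F)$ be a homomorphism. Consider the flat fibration
\begin{equation}
q:X_\rho:=(\tilde\Sigma\times F)/\pi_1(\Sigma)\longrightarrow\Sigma.
\end{equation}
The form $\omega_F$ descends to a closed $2$-form $\Omega$ on $X_\rho$. For any area form $\sigma$ on $\Sigma$, the form $\Omega+q^*\sigma$ is locally a product, and hence symplectic.

For a symplectic fibration, write $T^v$ for the vertical tangent bundle and $c_1^v$ for its first Chern class. If $\Sigma$ is closed, let $\eta$ be the pull-back of the class in $H^2(\Sigma)$ with integral $1$. Then
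\begin{equation}\label{eq:c1}
c_1(X_\rho)=c_1^v+\chi(\Sigma)\eta.
\end{equation}

Let $F_0=\mathbb P(\Om\oplus\Om(1))\to\CP^1$ be the one-point blow-up of $\CP^2$. It is a Fano surface with $c_1^2=8$. The circle acts on it by rotating the summand $\Om(1)$. Choose an invariant K\"ahler form in the class $c_1(F_0)$. Since $F_0$ is simply connected, the action is a loop $\gamma$ in $\Ham(F_0)$. For a suitable direction of $\gamma$, the fibration over the sphere with clutching loop $\gamma$ is
\begin{equation}
E=\mathbb P(\Om\oplus\Om(1,1))\longrightarrow\CP^1\times\CP^1\xrightarrow{\ \mathrm{pr}_1\ }\CP^1.
\end{equation}

\begin{lem}\label{lem:four}
For this $F_0$-fibration, $\int_E(c_1^v)^3=4$.
\end{lem}
\begin{proof}
Let $a$ and $b$ be the hyperplane classes of the two factors. Let $\xi$ be the first Chern class of the relative tangent bundle of $E\to\CP^1\times\CP^1$. It is the sum of the classes of the two disjoint coordinate sections, whose difference is $\pm(a+b)$. Hence $\xi^2=(a+b)^2=2ab$, and $\xi$ has degree $2$ on the fibers. Since $c_1^v=\xi+2b$ and $b^2=0$, we get $(c_1^v)^3=2ab\,\xi$, which has integral $4$.
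\end{proof}

We make this fibration flat, at the cost of increasing the genus of the base, using:
\begin{thm}[Banyaga \cite{Ban}]\label{banyaga}
For a closed connected symplectic manifold, the universal cover of the group of Hamiltonian diffeomorphisms is a perfect group.
\end{thm}

Let $\Sigma_h$ denote the closed surface of genus $h$.
\begin{lem}\label{lem:flat}
There are $h\geq3$ and $\rho_0:\pi_1(\Sigma_h)\to\Ham(F_0)$ such that $X_{\rho_0}$ is isomorphic, as a Hamiltonian fibration, to the pull-back of $E$ by a map $\Sigma_h\to\CP^1$ of degree one. On $X_{\rho_0}$, we have
\begin{equation}\label{eq:sixth}
c_1^v=[\Omega]+\tfrac16\eta.
\end{equation}
\end{lem}
\begin{proof}
By Theorem \ref{banyaga}, we can write $[\gamma]=\prod_{i=1}^h[\tilde\phi_i,\tilde\psi_i]$ in the universal cover of $\Ham(F_0)$. After adding trivial commutators, $h\geq3$. The images $\phi_i,\psi_i\in\Ham(F_0)$ satisfy the surface relation, so they define $\rho_0$.

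Bundles over a closed oriented surface with connected structure group are classified by the fundamental group of the structure group. For a flat bundle, the classifying element is, up to sign, the product of commutators of lifts of the monodromies; see Milnor \cite{Mil}. Thus $X_{\rho_0}$ is the pull-back of $E$ by a map of degree $\pm1$. We orient $\Sigma_h$ so that the degree is $+1$.

The class $c_1^v-[\Omega]$ vanishes on the fiber and $H^1(F_0)=0$. By the Serre spectral sequence, it equals $I\eta$ for some $I\in\R$. Moreover $\Omega^3=0$, because $\Omega$ is locally pulled back from a $4$-manifold. Lemma \ref{lem:four} now gives
\begin{equation}
4=\int_{X_{\rho_0}}([\Omega]+I\eta)^3=3I\int_{F_0}c_1(F_0)^2=24I.
\end{equation}
Hence $I=1/6$.
\end{proof}

\begin{notation}
Fix $h$ and $\rho_0$ as in Lemma \ref{lem:flat}. From now on,
\begin{equation}
N:=12h+1,\qquad F:=F_0^N,
\end{equation}
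and $\rho_1:\pi_1(\Sigma_h)\to\Ham(F)$ is the diagonal action of $\rho_0$. With the product form, $F$ is a simply connected symplectic Fano manifold.
\end{notation}

\begin{prop}\label{prop:fano}
Let $\Sigma$ be a closed surface of genus $g$, let $f:\Sigma\to\Sigma_h$ be a continuous map of degree $m$, and let $\rho=\rho_1\circ f_*$. Suppose that $\sigma$ is an area form with
\begin{equation}\label{eq:area}
\int_\Sigma\sigma=\frac{mN}{6}+2-2g.
\end{equation}
Then $(X_\rho,\Omega+q^*\sigma)$ is a symplectic Fano manifold with fundamental group $\pi_1(\Sigma)$. Its Chern numbers depend only on $m$ and $g$, and its Todd genus is $1-g$.
\end{prop}
\begin{proof}
The fibration $X_{\rho_1}$ is the $N$-th fiber power of $X_{\rho_0}$. Its classes $c_1^v$ and $[\Omega]$ are the sums of the classes pulled back from the factors. Hence (\ref{eq:sixth}) gives $c_1^v=[\Omega]+\frac N6\eta$ on $X_{\rho_1}$, and $c_1^v=[\Omega]+\frac{mN}6\eta$ on $X_\rho$. By (\ref{eq:c1}) and (\ref{eq:area}), we have $c_1(X_\rho)=[\Omega+q^*\sigma]$. The claim about $\pi_1$ holds because $F$ is simply connected.

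Let $E_N\to\CP^1$ be the $N$-th fiber power of $E$. Then $X_\rho$ is the pull-back of $E_N$ by a map of degree $m$, and $TX_\rho=T^v\oplus q^*T\Sigma$. So every Chern number of $X_\rho$ is $m$ times a characteristic number of $T^v$ over $E_N$, plus $2-2g$ times a combination of Chern numbers of $F$. For the Todd genus, this reads
\begin{equation}
\Td(X_\rho)=m\int_{E_N}\td(T^v)+(1-g)\Td(F).
\end{equation}
Similarly, $\Td(E_N)=\int_{E_N}\td(T^v)+\Td(F)$. Both $E_N$ and $F$ are towers of $\CP^1$-bundles, so they have Todd genus $1$. Thus the integral vanishes and $\Td(X_\rho)=1-g$.
\end{proof}

\subsection{Product regions}
The next lemma removes the monodromy over a subsurface with boundary, at the expense of area.

\begin{lem}\label{lem:product}
Let $U$ be a compact surface with non-empty boundary and an area form $\sigma_0$, and let $\rho:\pi_1(U)\to\Ham(F)$ be a homomorphism. There is a constant $A$ such that, for every area form $\sigma$ on $U$ of total area at least $A$, there is a symplectic embedding
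\begin{equation}
(U\times F,\ \sigma_0+\omega_F)\longrightarrow(\operatorname{int}X_\rho,\ \Omega+q^*\sigma)
\end{equation}
that induces an isomorphism on fundamental groups.
\end{lem}
\begin{proof}
By Moser's theorem for surfaces with boundary, a diffeomorphism isotopic to the identity carries $\sigma$ to $R\sigma_0$, where $R$ is the ratio of the areas. It lifts to a diffeomorphism of $X_\rho$ preserving $\Omega$. So it suffices to treat $\sigma=R\sigma_0$ for all large $R$.

The surface $U$ is a disc with bands attached, and the monodromy along each band is symplectically isotopic to the identity. Hence there is a smooth trivialization $X_\rho\cong U\times F$ that is symplectic on each fiber. Since $H^1(F)=0$ and $H^2(U)=0$, restriction to a fiber is injective on $H^2(U\times F)$. Therefore $\Omega=\omega_F+d\alpha$ for some $1$-form $\alpha$. On each fiber, $\alpha$ is closed, and hence exact. After subtracting the differential of a function, we may assume that $\alpha$ vanishes on vertical vectors. Put
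\begin{equation}
\omega_t=R\sigma_0+\omega_F+t\,d\alpha,\qquad t\in[0,1].
\end{equation}

Let $H_t$ be the $\omega_t$-orthogonal complement of the fibers. It does not depend on $R$. On $H_t$, we have $\omega_t=(R+u_t)\sigma_0$, where $u_t$ is a function on $U\times F$ that is also independent of $R$. By compactness, all $\omega_t$ are symplectic for large $R$.

Define $Z_t$ by $\omega_t(Z_t,\cdot)=-\alpha$. Since $\alpha$ vanishes on vertical vectors, $Z_t$ lies in $H_t$. Its norm in a fixed metric is therefore $O(1/R)$. Let $U'\subset U$ be the complement of an open collar of $\partial U$. For large $R$, the flow $\varphi_t$ of $Z_t$ is defined on $U'\times F$ for $t\in[0,1]$ and stays in the interior. It satisfies $\varphi_t^*\omega_t=\omega_0$. Thus $\varphi_1$ is a symplectic embedding of $(U'\times F,R\sigma_0+\omega_F)$ into $\operatorname{int}X_\rho$, isotopic to the inclusion.

Finally, for large $R$, the area of $(U',R\sigma_0)$ exceeds that of $(U,\sigma_0)$. By Moser's theorem again, $(U,\sigma_0)$ then embeds symplectically in $(U',R\sigma_0)$ as a deformation retract. Composing the two embeddings proves the lemma.
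\end{proof}

\section{Open mapping tori and surgery}\label{sec:surgery}
\subsection{Adding singular fibers}
Let $S$ be as in Theorem \ref{surgery}. Let $\operatorname{Mod}(S)$ be its mapping class group relative to the boundary. Since $h\geq3$, this group is perfect by results of Powell and Harer; see \cite{Kor}.

\begin{lem}\label{lem:V}
There are $\ell\geq1$, a surface $B$ of genus $\ell h$ with one boundary component, and a Lefschetz fibration $p:V\to B$ with fiber $S$ such that
\begin{enumerate}
\item a neighborhood of $\partial V$ is identified, over $B$, with a neighborhood of $\partial(B\times S)$;
\item each singular fiber has one node, whose vanishing cycle is non-separating;
\item $p_*:\pi_1(V)\to\pi_1(B)$ is an isomorphism.
\end{enumerate}
\end{lem}
\begin{proof}
Choose non-separating simple closed curves in $S$ that are freely homotopic to the $2h$ standard generators of $\pi_1(S)$. Take the Lefschetz fibration over a disc with these vanishing cycles, trivialized near the boundaries of the fibers. Let $\tau\in\operatorname{Mod}(S)$ be its total monodromy.

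By perfectness, $\tau^{-1}$ is a product of commutators. After adding trivial ones, we may take their number to be $\ell h$. For each commutator $[\phi,\psi]$, attach to the disc a pair of bands forming a handle, and extend the fibration over them with monodromies $\phi$ and $\psi$. The monodromy around the boundary of the resulting surface $B$ is trivial in $\operatorname{Mod}(S)$. This gives (1) and (2).

For (3), use the exact sequence $\pi_1(S)\to\pi_1(V)\to\pi_1(B)\to1$ of a Lefschetz fibration with connected fibers. The first map is trivial, because the vanishing cycles normally generate $\pi_1(S)$.
\end{proof}

\subsection{Symplectic structure}
Fix complex structures on $B$ and $S$. Both surfaces have boundary, so we can also fix a trivialization of the complex vector bundle $T(B\times S)$. All connections below are unitary for some Hermitian metric, and tensors near $\partial V$ are compared with those on $B\times S$ through Lemma \ref{lem:V}(1).

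\begin{prop}\label{prop:V}
There are area forms $\sigma_B=d\lambda_B$ and $\sigma_S=d\lambda_S$, a $1$-form $\lambda_V$ on $V$, an almost complex structure $J_V$, and a connection $\nabla_V$ on $(TV,J_V)$ with first Chern form $\kappa$, such that
\begin{enumerate}
\item near $\partial V$, we have $\lambda_V=\lambda_B+\lambda_S$, the structure $J_V$ is the product one, and $\nabla_V$ is the trivial connection;
\item the form $\omega_V:=d\lambda_V+\kappa$ tames $J_V$, and in particular is symplectic.
\end{enumerate}
\end{prop}
\begin{proof}
We first construct an exact symplectic form, by an exact version of the argument of Thurston and Gompf \cite[Section 10.2]{GS}. Choose $1$-forms $\lambda$ on $S$ and $\mu$ on $B$ whose differentials are area forms. Call $B\times\partial S\subset\partial V$ the horizontal boundary. We claim that every point of $B$ has a neighborhood $O$ and a $1$-form $\theta_O$ on $p^{-1}(O)$ such that $\theta_O=\lambda$ near the horizontal boundary and $d\theta_O$ is positive on the smooth part of each fiber.

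Near a regular value, pull back $\lambda$ by a trivialization that extends the given one near the horizontal boundary. Over a collar of $\partial B$, use the given trivialization.

Now let $C$ be a singular fiber. Near its node, choose oriented complex coordinates in which $p=z_1z_2$. Let $D$ be a small coordinate ball, and let $\lambda_{\mathrm{st}}$ be the standard primitive of the K\"ahler form on the chart. The surface $C^\circ=C\setminus\operatorname{int}D$ is connected, since the vanishing cycle is non-separating. For small $\epsilon>0$, the number
\begin{equation}
\int_{\partial S}\lambda-\epsilon\int_{C\cap D}d\lambda_{\mathrm{st}}
\end{equation}
is positive. Choose an area form on $C^\circ$ with this total area, equal to $d\lambda$ near $\partial S$ and to $\epsilon\,d\lambda_{\mathrm{st}}$ near $C\cap\partial D$. Integration identifies $H^2(C^\circ,\partial C^\circ)$ with $\R$. So, by Stokes' theorem, this area form has a primitive equal to $\lambda$ and to $\epsilon\lambda_{\mathrm{st}}$ near the respective boundary components. Extend it to a neighborhood of $C$ in $V$, keeping it equal to $\lambda$ near the horizontal boundary and to $\epsilon\lambda_{\mathrm{st}}$ on $D$. Its differential is positive on the nearby fibers: in $D$ because they are complex curves, and outside $D$ by compactness. This proves the claim.

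Take a finite cover of $B$ by such sets $O$ and a subordinate partition of unity $\{\zeta_O\}$. Arrange that the function of the collar equals $1$ near $\partial B$, and that the function associated with each critical value equals $1$ near that value. Set
\begin{equation}
\theta=\sum_O(\zeta_O\circ p)\,\theta_O.
\end{equation}
Then $\theta=\lambda$ near $\partial V$. On each fiber, $d\theta$ is a convex combination of the forms $d\theta_O$, so it is positive.

We check that $d(\theta+Lp^*\mu)$ is symplectic for a large constant $L$. Near a critical point, it is the sum of a K\"ahler form and a semi-positive $(1,1)$-form. Elsewhere, its square is $2L\,d\theta\wedge p^*d\mu+(d\theta)^2$, and the first term is positive and dominates.

Choose a compatible $J_V$ and a connection $\nabla_V$ that are as in (1) near $\partial V$. Since $V$ is compact, $K\,d(\theta+Lp^*\mu)+\kappa$ tames $J_V$ for a large constant $K$. It remains to put
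\begin{equation}
\lambda_V=K(\theta+Lp^*\mu),\qquad\lambda_B=KL\mu,\qquad\lambda_S=K\lambda.
\end{equation}
These data satisfy (1) and (2).
\end{proof}

\subsection{Proof of Theorem \ref*{surgery}}
Let $B$, $\sigma_B$ and $\sigma_S$ be as above, and write $W=B\times S$. Define $X'$ by removing the images of $j_1,\dots,j_r$ from $X$ and gluing in $r$ copies of $V\times Y$, using Lemma \ref{lem:V}(1).

\textbf{The fundamental group.} It suffices to treat one replacement. The boundary of $W\times Y$ is connected, so the closure $X^\circ$ of its complement in $X$ is connected. By van Kampen's theorem and $\pi_1(Y)=1$,
\begin{equation}
\pi_1(X)=\pi_1(X^\circ)*_{\pi_1(\partial W)}\pi_1(W),\qquad
\pi_1(X')=\pi_1(X^\circ)*_{\pi_1(\partial W)}\pi_1(V),
\end{equation}
where the right hand sides are push-outs of groups. By Lemma \ref{lem:V}, the map $\pi_1(\partial W)\to\pi_1(V)\cong\pi_1(B)$ factors through the projection $\pi_1(W)\to\pi_1(B)$. Hence $\pi_1(X')$ is the push-out of $\pi_1(X)$ and $\pi_1(B)$ over $\pi_1(W)=\pi_1(B)\times\pi_1(S)$. This is (\ref{eq:pi1}).

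\textbf{Chern forms.} Choose a compatible almost complex structure $J_Y$ on $Y$. Since $Y$ is Fano, $TY$ has a connection $\nabla_Y$ whose first Chern form is $\omega_Y$: start with any connection and add a suitable scalar $1$-form.

Let $\omega$ be the symplectic form of $X$. Choose a compatible $J$ on $X$ that is the product structure on each copy of $W\times Y$. Choose a connection $\nabla$ on $TX$ that is the sum of the trivial connection and $\nabla_Y$ on each copy. These glue with $J_V\oplus J_Y$ and $\nabla_V\oplus\nabla_Y$ to an almost complex structure $J'$ and a connection $\nabla'$ on $X'$.

The Chern forms of $\nabla$ and $\nabla'$ agree outside the replaced regions, and inside them they depend only on the chosen data on $V$ and $Y$. So each replacement changes each Chern number by a fixed constant. Let $c$ and $c'$ be the first Chern forms. Then
\begin{equation}\label{eq:chernforms}
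c=\omega_Y\ \text{ on }W\times Y,\qquad c'=\kappa+\omega_Y\ \text{ on }V\times Y.
\end{equation}

\textbf{The symplectic form.} Since $X$ is Fano, $\omega=c+d\Lambda$ for a $1$-form $\Lambda$ on $X$. On each copy of $W\times Y$, equation (\ref{eq:chernforms}) shows that $\Lambda-\lambda_B-\lambda_S$ is closed. We have $H^1(W\times Y)=H^1(B)\oplus H^1(S)$. Since $\partial S$ is connected, every class in $H^1(S)$ has a representative that vanishes near $\partial S$. Thus, after subtracting the differential of a function on $X$ from $\Lambda$, we may assume that on each copy
\begin{equation}
\Lambda=\lambda_B+\lambda_S+\beta_B+\beta_S.
\end{equation}
Here $\beta_B$ and $\beta_S$ are closed $1$-forms on $B$ and $S$, which may depend on the copy, and $\beta_S$ vanishes near $\partial S$.

Choose a function $\zeta$ on $B$ that equals $1$ near $\partial B$ and is supported in a collar over which all the data of Proposition \ref{prop:V} are standard. The form $\zeta\beta_S$ is defined over this collar and extends by zero to $V$. On the corresponding copy of $V\times Y$, put
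\begin{equation}
\Lambda'=\lambda_V+p^*\beta_B+\zeta\beta_S.
\end{equation}
This agrees with $\Lambda$ near $\partial B\times S\times Y$ because $\zeta=1$ there, and near $B\times\partial S\times Y$ because $\beta_S=0$ there. So $\Lambda'$ extends by $\Lambda$ to a $1$-form on $X'$. Define
\begin{equation}\label{eq:newform}
\omega':=c'+d\Lambda'.
\end{equation}

Outside the replaced regions, $\omega'=\omega$. On $V\times Y$, it is the member $t=1$ of the family
\begin{equation}
\omega'_t=\omega_V+t\,d\zeta\wedge\beta_S+\omega_Y,\qquad t\in[0,1].
\end{equation}
On the support of $d\zeta\wedge\beta_S$, we have $\omega_V=\sigma_B+\sigma_S$. The wedge products of $d\zeta\wedge\beta_S$ with $\sigma_B$, with $\sigma_S$ and with itself all vanish. Therefore
\begin{equation}
(\omega_V+t\,d\zeta\wedge\beta_S)^2=\omega_V^2,
\end{equation}
and every $\omega'_t$ is symplectic. The family is constant near $\partial V\times Y$, so it extends to a family of symplectic forms on $X'$. Since $\omega'_0$ tames $J'$, the Chern classes of $\omega'$ are those of $J'$. By (\ref{eq:newform}), we conclude that $c_1(X')=[c']=[\omega']$. \qed

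\begin{note}
The form $\omega'_0$ obtained by the naive gluing need not be Fano, since a non-zero class $[\beta_S]$ does not extend over $V$. The term $d\zeta\wedge\beta_S$ corrects the cohomology class and leaves the volume form unchanged. This is why Theorem \ref{surgery} needs no exactness assumption on the embeddings.
\end{note}

\section{Examples with prescribed fundamental group and applications}\label{sec:examples}
Let $h$, $N$, $F$ and $\rho_1$ be as in Section \ref{sec:flat}. Let $(S,\sigma_S)$ and $(B,\sigma_B)$ be as in Theorem \ref{surgery} for this $h$, so that $B$ has genus $\ell h$. Identify $S/\partial S$ with $\Sigma_h$, preserving orientations, and let $\rho_S:\pi_1(S)\to\Ham(F)$ be the homomorphism induced by $\rho_1$.

Fix a constant $A\geq1$ for which Lemma \ref{lem:product} holds in three cases: for $(S,\sigma_S)$ with $\rho_S$, for $(S,\sigma_S)$ with the trivial homomorphism, and for $(B,\sigma_B)$ with the trivial homomorphism. None of these choices depends on $G$.

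\subsection{Presenting groups by subsurfaces}
A finitely generated free group is the quotient of a closed surface group by finitely many relations. So any finitely presented group can be written as
\begin{equation}\label{eq:pres}
G=\pi_1(Q_0)/\nc{w_1,\dots,w_k},
\end{equation}
where $Q_0$ is a closed surface.

\begin{lem}\label{lem:present}
The surface $Q=Q_0\#\Sigma_h$ contains subsurfaces $U_0,\dots,U_k$, each diffeomorphic to $S$ and all disjoint from some disc, such that
\begin{equation}
\pi_1(Q)/\nc{\pi_1(U_0),\dots,\pi_1(U_k)}\cong G.
\end{equation}
\end{lem}
\begin{proof}
Obtain $Q$ from $Q_0$ by attaching $h$ tubes with all their feet in a disc $D$, which also contains the base point. Let $U_0$ be the union of the tubes and what remains of $D$. Then $U_0\cong S$ and $\pi_1(Q)/\nc{\pi_1(U_0)}=\pi_1(Q_0)$.

Slide one foot of the first tube around a loop representing $w_i$. Choose the loop to avoid the other feet, the base point, and a fixed small disc outside $D$. This defines a diffeomorphism $\phi_i$ of $Q$, and we let $U_i=\phi_i(U_0)$.

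Collapsing each tube to an arc maps $\pi_1(Q)$ onto $\pi_1(Q_0)*\langle t_1,\dots,t_h\rangle$, and maps $\pi_1(U_0)$ onto the free factor $\langle t_1,\dots,t_h\rangle$. On this quotient, $\phi_i$ multiplies $t_1$ by $w_i^{\pm1}$ and fixes the other $t_j$. Hence the image of $\pi_1(U_i)$ in $\pi_1(Q_0)$ is generated by $w_i$.
\end{proof}

Let $b=\lceil12A\rceil$, and fix an integer $s\geq\max(b,k+1)$. In particular, $s\geq2$. We refer to the elements of $\Z/s$ as colors.

\begin{prop}\label{prop:system}
Let $e\in\Z/s$. There are constants $g_*$ and $m_0$, depending on (\ref{eq:pres}) only through $k$ and the genus of $Q_0$, such that for every $m\geq m_0$ there exist
\begin{itemize}
\item a closed surface $\Sigma$ of genus $mh+g_*$, a map $f:\Sigma\to\Sigma_h$ of degree $m$, and an area form $\sigma$ satisfying (\ref{eq:area}),
\item disjoint subsurfaces $B_i\cong B$ of $\Sigma$, indexed by $i\in\Z/s$,
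\item a family $\cU$ of $m+s\ell+k+1$ subsurfaces $U\cong S$ of $\Sigma$, each with a color,
\end{itemize}
with the following properties, where $\rho=\rho_1\circ f_*$.
\begin{enumerate}
\item\label{sys:area} Each $B_i$ and each $U\in\cU$ has area at least $A$.
\item\label{sys:mon} On each $B_i$, the homomorphism $\rho$ is trivial. On each $U\in\cU$, it is either trivial or conjugate to $\rho_S$ under an orientation preserving identification $U\cong S$.
\item\label{sys:disj} Distinct members of $\cU$ with the same color are disjoint.
\item\label{sys:meet} A member of $\cU$ that meets $B_i$ has color $i+e$.
\item\label{sys:pi} $\pi_1(\Sigma)/\nc{\pi_1(U):U\in\cU}\cong G$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $P$ be a sphere with $m+s+1$ holes. Form $\Sigma$ by gluing the following surfaces to its boundary circles: $m$ copies $S_1,\dots,S_m$ of $S$, $s$ copies $B_i$ of $B$, and the surface $Q$ of Lemma \ref{lem:present} with a disc removed away from $U_0,\dots,U_k$. The genus of $\Sigma$ is $mh+g_*$, where $g_*=\operatorname{genus}(Q)+s\ell h$. Let $f$ collapse the complement of the interiors of the $S_j$ to a point and identify each $S_j/\partial S_j$ with $\Sigma_h$. It has degree $m$.

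The family $\cU$ has members of three kinds.
\begin{enumerate}
\item[(a)] Take $U_0,\dots,U_k$, with pairwise distinct colors.
\item[(b)] In the interior of each $B_i$, take $\ell$ disjoint copies of $S$ with planar complement, all with color $i+e$.
\item[(c)] Divide $S_1,\dots,S_m$ into $\lceil m/b\rceil$ groups of size at most $b$. For each group, choose a disc $D$ in the interior of $P$, and join it to each $S_j$ in the group by a band in $P$. Choose the discs and bands of different groups to be disjoint, and to avoid the other boundary circles of $P$. Take the subsurfaces
\[
S_j^+=S_j\cup(\text{its band})\cup D,
\]
with corners rounded, and give distinct colors to those in the same group.
\end{enumerate}
Members of different kinds are disjoint, and properties (\ref{sys:mon}), (\ref{sys:disj}) and (\ref{sys:meet}) hold by construction. Killing the fundamental groups of the members of kinds (b) and (c) turns $\pi_1(\Sigma)$ into $\pi_1(Q)$. So (\ref{sys:pi}) follows from Lemma \ref{lem:present}.

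It remains to distribute the area. Since $N=12h+1$, the total area required by (\ref{eq:area}) is
\begin{equation}\label{eq:available}
\frac{mN}{6}+2-2(mh+g_*)=\frac m6+2-2g_*.
\end{equation}
Choose pairwise disjoint small discs, one in each member of kinds (a) and (b), and consider them together with the discs $D$ from (c). Every $U\in\cU$ and every $B_i$ contains one of these discs. Giving each disc area $A$ uses a total of
\begin{equation}\label{eq:needed}
A\big(k+1+s\ell+\lceil m/b\rceil\big)\leq\frac m{12}+A(k+2+s\ell).
\end{equation}
Choose $m_0$ so that (\ref{eq:available}) exceeds the right hand side of (\ref{eq:needed}) for $m\geq m_0$. Then there is an area form of total area (\ref{eq:available}) that gives each disc area at least $A$. This proves (\ref{sys:area}).
\end{proof}

\subsection{Proof of Theorem \ref*{main}}
Fix presentations of the form (\ref{eq:pres}) for $G$ and for the trivial group, and an integer $s$ that is large enough for both. For large $m$, apply Proposition \ref{prop:system} twice. With the group $G$ and $e=0$, we obtain $(\Sigma,\rho,B_i,\cU)$. With the trivial group and $e=1$, we obtain $(\Sigma',\rho',B'_i,\cU')$. By Proposition \ref{prop:fano},
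\begin{equation}
X=X_\rho\times X_{\rho'}
\end{equation}
is a symplectic Fano manifold with fundamental group $\pi_1(\Sigma)\times\pi_1(\Sigma')$. It fibers over $\Sigma\times\Sigma'$ with fiber $Y:=F\times F$. Its dimension is $2n_0$, where
\begin{equation}
n_0:=2+4N=48h+6.
\end{equation}

Let $U\in\cU$ have color $i$. By properties (\ref{sys:area}) and (\ref{sys:mon}) and Lemma \ref{lem:product}, there is a symplectic embedding $S\times F\to X_\rho$ with image over $U$, which maps $\pi_1(S)$ onto $\pi_1(U)$. There is also a symplectic embedding $B\times F\to X_{\rho'}$ with image over $B'_i$. Their product is a symplectic embedding
\begin{equation}
j_U:B\times S\times Y\longrightarrow X\qquad\text{with image over }U\times B'_i.
\end{equation}
In the same way, each $U'\in\cU'$ of color $i'$ gives a symplectic embedding
\begin{equation}
j_{U'}:B\times S\times Y\longrightarrow X\qquad\text{with image over }B_{i'}\times U'.
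\end{equation}

These embeddings have disjoint images. Indeed, consider two members of $\cU$. If their colors differ, the corresponding surfaces $B'_i$ are disjoint. If their colors agree, they are themselves disjoint by (\ref{sys:disj}). The same applies to two members of $\cU'$. Finally, suppose that $U\times B'_i$ meets $B_{i'}\times U'$. Then $U$ meets $B_{i'}$, so $i=i'$ by (\ref{sys:meet}). Also $U'$ meets $B'_i$, so $i'=i+1$. This is impossible in $\Z/s$, since $s\geq2$.

Theorem \ref{surgery} now gives a symplectic Fano manifold $X'$ of dimension $2n_0$. By (\ref{sys:pi}),
\begin{equation}
\pi_1(X')\cong\frac{\pi_1(\Sigma)}{\nc{\pi_1(U):U\in\cU}}\times\frac{\pi_1(\Sigma')}{\nc{\pi_1(U'):U'\in\cU'}}\cong G.
\end{equation}

As $m\to\infty$, both surfaces have genus $mh+O(1)$, and the number of replacements is $r=2m+O(1)$. The Euler characteristic and the Todd genus are linear combinations of Chern numbers, and both are multiplicative under products. So Proposition \ref{prop:fano} and Theorem \ref{surgery} give
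\begin{equation}
\chi(X')=4\chi(F)^2h^2m^2+O(m),\qquad\Td(X')=h^2m^2+O(m).
\end{equation}
Since $\chi(F)=4^N$, both tend to infinity. This proves the theorem for $n=n_0$. For $n>n_0$, take the product with $\CP^{n-n_0}$, with the Fubini--Study form scaled to represent its first Chern class. \qed

\subsection{Applications}
\begin{proof}[Proof of Corollary \ref{cor:sc}]
Apply Theorem \ref{main} to the trivial group. Since the Euler characteristics tend to infinity, we obtain infinitely many homotopy types. By \cite{KMM}, smooth complex Fano varieties of dimension $n$ form finitely many deformation families, so their Euler characteristics are bounded. Hence all but finitely many of our manifolds are not homotopy equivalent to one of them. A complex structure compatible with the symplectic form would make it a K\"ahler form representing $c_1$, and the manifold would then be a Fano variety by Kodaira's embedding theorem.
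\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:chern}]
Present $\Z/d$ as in (\ref{eq:pres}), where $Q_0$ is a torus with standard generators $x,y$, and the relators are $w_1=x^d$ and $w_2=y$. The genus of $Q_0$ and the number of relators do not depend on $d$. Hence, in the proof of Theorem \ref{main}, we can use the same $s$ and $m$ for all $d$. The genera of $\Sigma$ and $\Sigma'$ and the number $r$ are then independent of $d$. By Proposition \ref{prop:fano} and Theorem \ref{surgery}, so are all the Chern numbers of the resulting manifolds.
\end{proof}

\end{document}
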